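\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newenvironment{pf}{\smallskip\noindent{\bf Proof.}\ }{\qed\smallskip}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbL}{{\mathbb L}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\groth}{K_0[{\mathcal V}_{\bbC}]}
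\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\pt}{{\rm pt}}

\title{A Hodge-theoretic criterion for irrationality of motivic zeta-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $\groth$ be the Grothendieck ring of complex varieties, and let $\bbL=[\bbA^1]$. The {\bf motivic zeta-function} of a variety $X$ is
$$\zeta_X(t)=\sum_{n=0}^\infty[\Sym^nX]\,t^n .$$
Its analogue over a finite field specializes, by counting points, to a series which Dwork proved to be rational. Kapranov \cite{Ka} showed that $\zeta_X(t)$ is rational for curves and raised the question for all varieties. Larsen and Lunts found counterexamples \cite{LL1}, and then proved that the zeta-function of a surface is rational exactly when its Kodaira dimension is $-\infty$ \cite[Theorem~1.1]{LL2}.

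Shein \cite{Sh} has extended their irrationality theorem to non-singular projective varieties of dimension $>1$ which have Kodaira dimension $\ge0$ or carry a non-zero holomorphic form of positive even degree; see also Burke \cite{Bu}. Ershov \cite{Er} treats certain unirational and Fano varieties by means of unramified cohomology. The measures of Shein and Ershov vanish on $\bbL$. They therefore give no information about rational varieties, or about the ring $\groth[\bbL^{-1}]$, over which Denef and Loeser conjectured rationality \cite[Conjecture~7.5.1]{DL}. For the ground field $\bbQ$ that conjecture was disproved in \cite{LL3}, using the Galois action on the cohomology of a particular K3 surface.

We give an obstruction which applies in every dimension, survives the inversion of $\bbL$, and can be read off from Hodge numbers. Let $h^{a,b}\colon\groth\to\bbZ$ be the additive map which gives the usual Hodge numbers on non-singular projective varieties. Let $\cM$ be obtained from $\groth$ by inverting all non-zero integer polynomials in $\bbL$.

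\begin{thm}
\label{main}
Let $X$ be any complex variety such that $h^{a,b}(X)\ne0$ for some $a,b$ with $|a-b|\ge2$. Then $\zeta_X(t)$ is not rational over $\groth$, over $\groth[\bbL^{-1}]$, or over $\cM$.
\end{thm}

The range $|a-b|\ge2$ is best possible (Remark~\ref{sharp}). The variety need not be non-singular, complete, or general in its family. For instance, every non-singular cubic fourfold has irrational zeta-function, including those which are rational varieties. More generally, the criterion for surfaces has the following counterpart.

\begin{cor}
\label{ci}
Let $X$ be a non-singular, non-linear complete intersection of dimension $n\ge2$ in projective space.

i) If $n$ is even, then $\zeta_X(t)$ is rational if and only if $X$ is a quadric, an intersection of two quadrics, or a cubic surface.

ii) Suppose $n$ is odd and $X$ is not an intersection of three quadrics, a cubic fivefold, or a threefold of type $(3)$, $(4)$ or $(2,3)$. Then $\zeta_X(t)$ is rational if and only if $X$ is a quadric or an intersection of two quadrics.
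\end{cor}

Three notions of rationality are distinguished in \cite{LL2}; we recall them in \S2. Our statements hold for both global and determinantal rationality, and Theorem~\ref{strong} also excludes algebraic equations. We do not disprove pointwise rationality. Nor do we recover the results of \cite{LL2,Sh} for varieties, such as Enriques surfaces, whose Hodge numbers all satisfy $|a-b|\le1$.

The plan of the proof comes from \cite{LL3}. For each large prime $p$ one finds a measure under which $\zeta_X(t)$ agrees with a rational function of bounded degree modulo $t^p$, but not modulo $t^{p+1}$. In \cite{LL3} the coefficient of $t^p$ is controlled through the Hilbert scheme of a surface, and the discrepancy is detected by a Galois group. We need substitutes for both.

The substitute for the Hilbert scheme is a Chow motive $A$ with coefficients in $\bbF_p$, which differs from the motive of $\Sym^pX$ by Tate twists of $X$ (\S4). Rationality would force $A$ to have certain direct summands. When $a+b$ is even, these are excluded by their Hodge types. When $a+b$ is odd, such a summand would give an algebraic correspondence sending a class $u$ to a multiple of its Steenrod power $u^{\otimes p}$ in equivariant cohomology. We exclude this by comparing the poles of the two classes in prismatic cohomology (\S6).

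Varieties are reduced, separated and of finite type over $\bbC$. The rule $\zeta_{\xi+\xi'}=\zeta_\xi\zeta_{\xi'}$ extends the zeta-function from quasi-projective varieties to all classes $\xi\in\groth$.

\section{Irrationality criteria for power series}

Let $f=\sum a_it^i$ be a power series over a commutative ring. Put $D_i^m=\det(a_{i+r+s})_{0\le r,s<m}$, with $D_i^0=1$. Following \cite{LL2}, we call $f$
\begin{itemize}
\item {\bf globally rational} if it is the only solution of an equation $gx=h$ with $g,h$ polynomials;
\item {\bf determinantally rational} if there are $m,n\ge0$ with $D_i^{m+1}=0$ for all $i>n$;
\item {\bf pointwise rational} if it becomes rational under every homomorphism to a field.
\end{itemize}
Each condition implies the next \cite[Proposition~2.4]{LL2}. The second is preserved by ring homomorphisms, and it gives a bound on degrees which is the same in every field.

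\begin{lemma}
\label{hankel}
If $f$ has coefficients in a field and $D_i^{m+1}=0$ for all $i>n$, then $f$ is a quotient of polynomials of degree $\le m+n+1$.
\end{lemma}

\begin{pf}
We use induction on $m$, the case $m=0$ being clear. The Desnanot--Jacobi identity gives $(D_{i+1}^m)^2=D_i^mD_{i+2}^m$ for $i>n$. Hence the $D_i^m$ with $i>n+1$ are either all zero or all non-zero. In the first case we apply the induction hypothesis to $(m-1,n+1)$. In the second, the kernel of the matrix defining $D_i^{m+1}$ is a line, cut out both by its first $m$ rows and by its last $m$ rows. This line is therefore independent of $i>n+1$, which gives a linear recurrence of order at most $m$.
\end{pf}

\begin{lemma}
\label{approx}
Let $F$ be a field, and let $R=h/g$, where $g,h\in F[t]$ have degree $\le B$ and $g(0)=1$. Let $f\in F[[t]]$ be such that $f-R$ vanishes to order exactly $p$. If $P(t,f)=0$ for a non-zero $P\in F[t,y]$ of degree $\le D$ in each variable, then $p\le D(B+1)$.
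\end{lemma}

\begin{pf}
Divide $g^DP(t,R+y)$ by the largest possible power of $y$. The resulting polynomial $P_1$ has degree $\le D(B+1)$ in $t$, and $P_1(t,f-R)=0$. Thus $t^p$ divides the non-zero polynomial $P_1(t,0)$.
\end{pf}

\section{A rationality theorem}

Let $\cK\subset\groth$ be the $\bbZ[\bbL]$-submodule generated by varieties of dimension $\le1$. By the theorems of Totaro and Kapranov \cite[Proposition~3.3, Theorem~3.7]{LL2}, the zeta-function of every element of $\cK$ is globally rational. The following elementary fact provides the positive part of Corollary~\ref{ci}.

\begin{prop}
\label{quadrics}
The class of a quadric, or of a non-singular complete intersection of two quadrics, lies in $\cK$.
\end{prop}

\begin{pf}
First consider a family of quadrics over a base of dimension $\le1$, the form being allowed to degenerate or vanish. If a form $q$ is obtained from $q'$ by adding a variable which does not occur, the classes of the projective zero loci satisfy $[q]=1+\bbL[q']$. If $q=xy+q'$ on $\bbP^N$, then $[q]=\bbL^{N-1}+1+\bbL[q']$. These formulas also hold over a base. By Tsen's theorem they reduce us, over a dense open subset of the base, to non-degenerate forms of rank $\le2$, whose zero loci are finite over it. By Noetherian induction the total space has class in $\cK$.

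Now let $X\subset\bbP^N$ be a non-singular intersection of two quadrics through $x=(1:0:\cdots:0)$. Its equations are $x_0l_i+r_i=0$ for $i=1,2$, where $l_i,r_i$ do not involve $x_0$ and the linear forms $l_1,l_2$ are independent. In $\bbP^{N-1}\times\bbP^1$ consider the two families of quadrics
$$Q=\{s_2l_1=s_1l_2,\ s_2r_1=s_1r_2\},\qquad Q'=Q\cap\{l_1=l_2=0\}$$
over $\bbP^1$. Projection from $x$ identifies $X\setminus\{l_1=l_2=0\}$ with $Q\setminus Q'$. The rest of $X$ is a cone over $X'=\{r_1=r_2=0\}\subset\bbP^{N-3}$, and $[Q']=[\bbP^{N-3}]+\bbL[X']$. Hence $[X]=[Q]+1-[\bbP^{N-3}]\in\cK$.
\end{pf}

\begin{remark}
\label{sharp}
Let $E$ be an elliptic curve. Integer combinations of the classes $\bbL^i$ and $\bbL^i[E]$ realize every finitely supported symmetric array of integers $h^{a,b}$ ($a,b\ge0$) which vanishes for $|a-b|\ge2$. Together with Theorem~\ref{strong}, this determines exactly which arrays are the Hodge numbers of a class with globally rational zeta-function.
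\end{remark}

\section{The motive of the $p$th symmetric power}

Let $p$ be an odd prime. Let $DM$ be Voevodsky's category of motives over $\bbC$ with coefficients in $\bbF_p$. It is compactly generated by its subcategory $DM_{gm}$ of geometric motives \cite{V1}. We put $L=\bbF_p(1)[2]$, and write $H^*$ for the mod $p$ Betti cohomology of a motive. We use the following facts.

(M1) The motive with compact support $M^c(Z)$, which equals $M(Z)$ when $Z$ is projective, defines a ring homomorphism $\groth\to K_0(DM_{gm})$ \cite{V1}.

(M2) The category $DM_{gm}$ carries Bondarko's weight structure \cite{Bo}, whose construction is the same with coefficients in $\bbF_p$. There are classes $w_{\le0}$ and $w_{\ge0}$, closed under extensions, whose intersection consists of the Chow motives. Motives of non-singular varieties lie in $w_{\le0}$, and motives of projective varieties lie in $w_{\ge0}$. An object lies in $w_{\le0}$ if and only if it has no non-zero map to $T[s]$ for any Chow motive $T$ and $s>0$. Finally, $K_0(DM_{gm})$ is the Grothendieck ring of the additive category of Chow motives.

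(M3) If a finite group $\Gamma$ acts on a non-singular quasi-projective variety $Z$, and $\Gamma'\subset\Gamma$, there is a transfer $M(Z/\Gamma)\to M(Z/\Gamma')$. It is given by a finite correspondence which is natural in $Z$ \cite[\S\S5--6]{SV}. Followed by the projection, it is multiplication by $[\Gamma:\Gamma']$. For $\Gamma'=1$, the composite in the other order is $\sum_{\sigma\in\Gamma}\sigma$.

By (M3), $M(\Sym^mX)$ is the categorical symmetric power of $M(X)$ for $m<p$. For $m=p$ we compare with the Borel construction, as in the theory of Steenrod operations; cf. \cite{V2,V3}.

Let $X$ be connected, non-singular and projective. Put $Y=X^p$ and $\Gamma=S_p$, and let $G\subset\Gamma$ be generated by a $p$-cycle. We identify $X$ with the diagonal of $Y$. Let $\bbA_r$ be the sum of $r$ copies of the standard $(p-1)$-dimensional representation of $\Gamma$. Let $\bbP_r$ be its projective completion, and $E_r=\bbA_r\setminus0$. Then $G$ acts freely on $E_r$. For a $\Gamma$-variety $Z$ put
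$$M(Z_\Gamma)=\varinjlim_r M\bigl((Z\times E_r)/\Gamma\bigr),$$
the colimit being taken in sheaves with transfers. Define $M(Z_G)$ in the same way. By (M3), $M(Z_\Gamma)$ is a retract of $M(Z_G)$. Since the stabilizers on $E_r$ have order prime to $p$, the cohomology of $M(Z_\Gamma)$ is the equivariant cohomology $H^*_\Gamma(Z)$.

\begin{lemma}
\label{square}
The following square is homotopy cocartesian:
$$\begin{array}{ccc}
M(X_\Gamma)&\longrightarrow&M(Y_\Gamma)\\
\downarrow&&\downarrow\\
M(X)&\longrightarrow&M(\Sym^pX).
\end{array}$$
\end{lemma}

\begin{pf}
By (M3) we may replace $\Gamma$ by $G$, and $\Sym^pX$ by $Y/G$. Let $Z$ be $X$ or $Y$. Scaling gives $M(Z/G)=M((Z\times\bbA_r)/G)$. It also contracts $\bbP_r\setminus0$ equivariantly onto the hyperplane at infinity. By Zariski excision and localization, the cone of $M((Z\times E_r)/G)\to M(Z/G)$ is therefore $M^c((Z\times\bbA_r)/G)$.

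Put $U=Y\setminus X$. The total cone of the square at stage $r$ is then $M^c((U\times\bbA_r)/G)$. As $G$ acts freely on $U$, the variety $(U\times\bbA_r)/G$ is a vector bundle over $U/G$. So the cone is $M^c(U/G)\otimes L^{r(p-1)}$.

For geometric motives $T,T'$ we have $\Hom(T,T'\otimes L^c)=0$ when $c$ is large, because $H^i(W,\bbF_p(m))=0$ for non-singular $W$ and $i>m+\dim W$. Hence the colimit of the cones is zero.
\end{pf}

For $N\le\infty$ put $Q_N=\bigoplus_{i=1}^NL^{i(p-1)}$. The next lemma restates the computation in \cite[\S6]{V2}.

\begin{lemma}
\label{classifying}
$M(\pt_\Gamma)\cong\bbF_p\oplus Q_\infty\oplus Q_\infty[-1]$.
\end{lemma}

\begin{pf}
The motive $M(\pt_G)$ does not depend on the representations used to define it. It is thus the motive of the complement of the zero section in $\cO(-p)$ over $\bbP^\infty$. The Euler class vanishes mod $p$, so $M(\pt_G)=\bigoplus_{s\ge0}\bbF_p(\lceil s/2\rceil)[s]$. There are no non-zero maps between different summands, since the mod $p$ motivic cohomology of $\bbC$ lies in cohomological degree $0$. A retract is therefore a partial sum, determined by its Betti cohomology. The reduced cohomology of $S_p$ lies in the degrees $2i(p-1)$ and $2i(p-1)-1$, $i\ge1$, and is non-zero in each.
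\end{pf}

Thus restriction to the diagonal has components
$$\res_0\colon H^s_\Gamma(Y)\to H^s(M(X)\otimes Q_\infty),\qquad
\res_1\colon H^{s-1}_\Gamma(Y)\to H^s(M(X)\otimes Q_\infty).$$
For $s\le2N(p-1)$ we may replace $Q_\infty$ here by $Q_N$.

\begin{prop}
\label{pure}
For every large $N$ there are a Chow motive $A$ and morphisms
$$M(Y_\Gamma)\xrightarrow{\ \beta\ }A\xrightarrow{\ \gamma\ }M(Y),\qquad
M(X)\otimes Q_N\xrightarrow{\ \rho\ }A\xrightarrow{\ \iota\ }M(X)\otimes Q_N$$
with the following properties.

i) $[M(\Sym^pX)]=[A]-[M(X)\otimes Q_N]$.

ii) If $q$ is the composite of $M(Y)\to M(Y_\Gamma)$ and $\beta$, then $\gamma q=\sum_{\sigma\in\Gamma}\sigma$.

iii) In degrees $s\le2N(p-1)$ we have $\rho^*=\res_0\circ\beta^*$, and the sequence
$$H^{s-1}_\Gamma(Y)\xrightarrow{\res_1}H^s(M(X)\otimes Q_N)\xrightarrow{\ \iota^*\ }H^s(A)\xrightarrow{\ \beta^*\ }H^s_\Gamma(Y)$$
is exact.
\end{prop}

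\begin{pf}
Write $X_N=M(X)\otimes Q_N$ and $S=M(\Sym^pX)$. The two lemmas give a distinguished triangle $X_\infty\oplus X_\infty[-1]\to M(Y_\Gamma)\to S$. Let $A_\infty$ be the cone of $X_\infty[-1]\to M(Y_\Gamma)$. By the octahedral axiom we have triangles
\begin{gather}
X_\infty[-1]\to M(Y_\Gamma)\to A_\infty\to X_\infty,\label{trione}\\
X_\infty\to A_\infty\to S\to X_\infty[1],\label{tritwo}
\end{gather}
where the first map of (\ref{tritwo}) is the composite through $M(Y_\Gamma)$. Since $S$ is compact, the last map of (\ref{tritwo}) factors through $X_N[1]$ for large $N$. So (\ref{tritwo}) is the sum of a trivial triangle and a triangle $X_N\xrightarrow{\rho}A\to S$ in $DM_{gm}$. This proves (i), and shows that $A\in w_{\ge0}$.

Let $T$ be a Chow motive and $s>0$. The varieties $(Y\times E_r)/G$ are non-singular, so their motives have no non-zero maps to $T[s]$. Their groups of maps to $T$ are summands of Chow groups which stabilize as $r$ grows \cite{To}. The Milnor sequence now gives $\Hom(M(Y_G),T[s])=0$. The same vanishing follows for the retract $M(Y_\Gamma)$, then for $A_\infty$ by (\ref{trione}), and then for its summand $A$. Hence $A\in w_{\le0}$, and $A$ is a Chow motive.

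Define $\beta$ and $\iota$ from (\ref{trione}), using the inclusion of $A$ in $A_\infty$ and the projections onto $A$ and $X_N$. The complementary summands have no cohomology in degrees $\le2N(p-1)$, which gives (iii). Let $\gamma$ be the map $A\to S$ followed by the transfer. Then (ii) follows from (M3).
\end{pf}

\section{Motivic measures $\mu_p$}

From now on we fix connected non-singular projective varieties $X_1,\ldots,X_h$ of dimension $\le d$. Let $B$ be the sum of all their Betti numbers. We always assume that $p>\max(B,4d+2)$ and that their integral cohomology has no $p$-torsion.

Our measures take values in Grothendieck rings of homological motives to which some correspondences have been adjoined. This device, due to Andr\'e \cite{An}, lets us avoid the standard conjectures.

Let $\kappa$ be $\bbF_p$ or $\overline\bbF_p$. Let $\Theta$ be a set of homogeneous classes of even degree in the spaces $H^*(X_l\times X_{l'},\kappa)$; two choices will be made later. A cohomology class on a non-singular projective variety $W$ is {\bf admissible} if it is a $\kappa$-linear combination of classes
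\begin{equation}
\label{adm}
\int_{W'}[Z]\cdot(\theta_1\otimes\cdots\otimes\theta_m).
\end{equation}
Here $m\ge0$, the $\theta_i$ belong to $\Theta$, $W'$ is the product of the varieties carrying them, and $Z$ is an algebraic cycle on $W\times W'$. Algebraic classes and elements of $\Theta$ are admissible. Admissibility is preserved by external products, pull-backs and push-forwards, hence by cup products and by composition of correspondences.

The usual construction of pure motives, with admissible classes as correspondences, gives an idempotent complete rigid tensor category $\cC$. Its objects are graded vector spaces, and its morphisms are certain linear maps of degree $0$. Cohomology with coefficients in $\kappa$ is a contravariant tensor functor $H$ from Chow motives to $\cC$. We write $V\langle j\rangle=V\otimes H(L^j)$; this raises degrees by $2j$.

As Hom spaces are finite dimensional, $\cC$ has the Krull--Schmidt property. A morphism $f$ is {\bf negligible} if $gf$ has supertrace zero for every morphism $g$ in the opposite direction. An object is negligible if its identity is. Negligible morphisms form a tensor ideal. Let $\cR$ be the Grothendieck ring of the quotient category. Note that a non-zero object of dimension $<p$ which is concentrated in one degree is not negligible. The following argument is standard; cf. \cite{BC,AK}.

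\begin{lemma}
\label{reduced}
The classes of the non-negligible indecomposable objects of $\cC$ form a $\bbZ$-basis of $\cR$. If $0\ne\delta\in\cR$, there is a homomorphism from $\cR$ to a field of characteristic $0$ which does not kill $\delta$ and sends $[H(L)]$ to a transcendental element.
\end{lemma}

\begin{pf}
The endomorphism ring of an indecomposable object is local with nilpotent radical, and nilpotent maps have supertrace zero. So every non-isomorphism between indecomposables is negligible. The quotient category is therefore semisimple, with the stated simple objects.

The form $(x,y)=\dim\Hom(x,y)$ on $\cR$, computed in the quotient category, is positive definite. It satisfies $(xy,z)=(y,x^\vee z)$. If $x^2=0$, then $(xx^\vee,xx^\vee)=(x^2,x^2)=0$, so $(x,x)=(xx^\vee,1)=0$. Thus $\cR$ is reduced.

The twists $\langle j\rangle$ permute the basis freely. Hence $\cR$ embeds in its localization at the non-zero integer polynomials in $[H(L)]$. This localization is reduced, so it has a prime ideal not containing $\delta$.
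\end{pf}

For a non-negligible indecomposable $T$, let $m_T\colon\cR\to\bbZ$ be the coefficient of $[T]$. By (M1) and (M2), the functor $H$ defines a motivic measure
$$\mu_p\colon\groth\to\cR .$$

Let $X$ be one of the $X_l$. Suppose that $H(X)=\bigoplus_\alpha V_\alpha$ in $\cC$, where $V_\alpha$ is concentrated in degree $k_\alpha$. Let $S^m$ and $\bigwedge^m$, for $m<p$, be the categorical symmetric and exterior powers, with the usual sign rule. Define
$$R_\alpha(t)=\begin{cases}
\sum_{m\le\dim V_\alpha}[S^mV_\alpha]\,t^m&\text{if $k_\alpha$ is odd,}\\[3pt]
\bigl(\sum_{m\le\dim V_\alpha}[\bigwedge^mV_\alpha](-t)^m\bigr)^{-1}&\text{if $k_\alpha$ is even,}
\end{cases}$$
and $R_X=\prod_\alpha R_\alpha$.

For $m<p$, the coefficient of $t^m$ in $R_\alpha$ is $[S^mV_\alpha]$. Indeed, the omitted powers of index $<p$ vanish, and the Koszul identity holds because $\bbF_p[S_m]$ is semisimple. Let $r_\alpha$ be the coefficient of $t^p$. It is zero if $k_\alpha$ is odd. If $k_\alpha$ is even, it is a combination of objects concentrated in degree $pk_\alpha$, and it equals $[V_\alpha^{\otimes p}]$ if moreover $\dim V_\alpha=1$.

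Apply Proposition~\ref{pure} with $N>d$. Order the indices $\alpha$, and let
$$J=\bigoplus_{(m_\alpha)}\ \bigotimes_\alpha S^{m_\alpha}V_\alpha\qquad\Bigl(\sum_\alpha m_\alpha=p,\ \text{all }m_\alpha<p\Bigr).$$
This is a direct summand of $H(Y)=H(X)^{\otimes p}$; let $\pi$ be the projection onto it. By Proposition~\ref{pure}(ii), $\pi q^*\gamma^*$ acts on the summands of $J$ by the non-zero scalars $\prod m_\alpha!$. Hence
$$H(A)\cong J\oplus A',\qquad A'=\ker(\pi q^*).$$
The coefficient of $t^p$ in $R_X$ is $[J]+\sum r_\alpha$. So (M3) and Proposition~\ref{pure}(i) give
\begin{equation}
\label{defect}
\begin{gathered}
\mu_p(\zeta_X(t))\equiv R_X(t)+\delta_Xt^p\pmod{t^{p+1}},\\
\delta_X=[A']-\sum_{i=1}^N[H(X)\langle i(p-1)\rangle]-\sum_\alpha r_\alpha .
\end{gathered}
\end{equation}

To study $A'$ we recall some classical facts \cite[Chapters V, VII, VIII]{SE}. Write $H^*(G,\bbF_p)=\bbF_p[\epsilon,v]/(\epsilon^2)$, with $\epsilon$ in degree $1$ and $v$ in degree $2$. Restriction from $\Gamma$ to $G$ is injective. It identifies $H^{>0}(\Gamma,{\rm sgn}^m)$ with the span of the $v^i$ and $\epsilon v^{i-1}$ with $i>0$ and $i\equiv m(p-1)/2\pmod{p-1}$. We have $H^*_\Gamma(Y)=H^*(\Gamma,H^*(X)^{\otimes p})$, and likewise for $G$.

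For $u\in H^m(X,\bbF_p)$, let $P(u)\in H^{mp}_G(Y)$ be the class of $u^{\otimes p}$. Its restriction to the diagonal is expressed through the Steenrod operations on $u$. Those of positive degree vanish by our assumptions on $p$, so
\begin{equation}
\label{steenrod}
P(u)|_X=c_m\,u\otimes v^{m(p-1)/2},\qquad c_m\in\bbF_p^\times .
\end{equation}
With coefficients in $\overline\bbF_p$ the same holds, with $u$ replaced on the right by its Frobenius conjugate.

Fix $k$ with $1\le k\le2d$, and put
\begin{equation}
\label{jn}
j=\lceil k/2\rceil(p-1),\qquad n=k+2j.
\end{equation}
The part of $\bigoplus_iH(X)\langle i(p-1)\rangle$ in degree $n$ is $H^k(X)\langle j\rangle$. Since $\beta^*\iota^*=0$ in this degree, we have morphisms in $\cC$
\begin{equation}
\label{three}
H^k(X)\langle j\rangle\xrightarrow{\ \iota^*\ }A'\xrightarrow{\ \rho^*\ }H^k(X)\langle j\rangle .
\end{equation}

\begin{lemma}
\label{degn}
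i) If $k$ is even and all $V_\alpha$ have dimension $1$, then (\ref{three}) is exact in the middle in degree $n$.

ii) If $k$ is odd and $\kappa=\bbF_p$, then $\rho^*$ is injective in degree $n$. For $y\in A'$ of degree $n$, the image of $\beta^*y$ in $H^n_G(Y)$ is $P(\rho^*y)\,v^{(p-1)/2}$, up to a factor in $\bbF_p^\times$.
\end{lemma}

\begin{pf}
The $\Gamma$-module $H(X)^{\otimes p}$ is the sum of the $V_\alpha^{\otimes p}$ and of modules induced from proper Young subgroups. The latter are projective, and $\pi$ maps their invariants isomorphically onto $J$. Therefore $\beta^*$ maps $A'$ into
$$\Pi^*=\bigoplus_\alpha H^*(\Gamma,V_\alpha^{\otimes p}).$$
In the same way, $V_\alpha^{\otimes p}$ is the sum of a projective module and the lines spanned by $u^{\otimes p}$, where $u$ runs over a basis of $V_\alpha$. On these lines $\Gamma$ acts by ${\rm sgn}^{k_\alpha}$. So the higher cohomology of $V_\alpha^{\otimes p}$ lies in the total degrees
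$$k_\alpha+2i(p-1)\quad\text{and}\quad k_\alpha+2i(p-1)-1,\qquad 2i>k_\alpha .$$
Such a degree can equal $n$ only if $i=\lceil k/2\rceil$ and $k_\alpha\in\{k,k+1\}$, hence only if $k_\alpha=k$ is odd. The invariants of $V_\alpha^{\otimes p}$ lie in degree $pk_\alpha$. They vanish if $k_\alpha$ is odd, since $\dim V_\alpha<p$. If $k_\alpha$ is even, then $pk_\alpha=n$ only for $k_\alpha=k$.

In case (i), $\Pi^n$ therefore has a basis consisting of classes $P(u)$, where $u$ runs over a basis of $H^k(X)$. By (\ref{steenrod}), $\res_0$ is injective on $\Pi^n$. The claim follows from Proposition~\ref{pure}(iii).

In case (ii), $\Pi^n$ consists of the classes $P(u)v^{(p-1)/2}$ with $u\in H^k(X)$. By (\ref{steenrod}), $\res_0$ sends such a class to a fixed non-zero multiple of $u$. Likewise $\Pi^{n-1}$ contains the classes $P(u)\epsilon v^{(p-3)/2}$, and $\res_1$ maps these onto $H^k(X)\langle j\rangle$. By Proposition~\ref{pure}(iii), $\beta^*$ is injective in degree $n$, and both assertions follow.
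\end{pf}

\section{Poles in prismatic cohomology}

This section is needed only for cohomology of odd degree. The use of $p$-adic Hodge theory to restrict the supports of mod $p$ classes goes back to Bloch and Esnault \cite{BE}; Farb, Kisin and Wolfson \cite{FKW} used prismatic cohomology for this purpose.

Spread out the $X_l$ to smooth projective schemes, with free Hodge cohomology, over a subring of $\bbC$ which is smooth over $\bbZ$. For large $p$, the completion of this ring at a closed point of characteristic $p$ is a power series ring over an unramified extension of $\bbZ_p$. A sufficiently general point of the corresponding polydisc embeds the ring in the ring of integers $\cO$ of $C=\bbC_p$. Extend the embedding to an isomorphism $\bbC\cong C$. We obtain smooth projective models $\cX_l$ over $\cO$ with all $H^b(\cX_l,\Omega^a)$ free.

The tilt $\cO^\flat$ is a rank one valuation ring of characteristic $p$, with algebraically closed fraction field $C^\flat$. Choose $\varpi$ with $\cO^\flat/\varpi=\cO/p$, and normalize the valuation by $\val(\varpi)=p-1$.

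Let $\cW$ be smooth and projective over $\cO$, with generic fiber $W$. Let $K$ be the reduction mod $p$ of the prismatic complex of its $p$-adic completion, relative to $A_{\inf}$. This is a derived $\varpi$-complete complex of sheaves of $\cO^\flat$-modules, with a product and a semilinear Frobenius $\varphi$. It has the following functorial properties \cite[Theorems 6.3, 9.1, 15.3]{BS}.

(P1) The $q$th cohomology sheaf of $\bar K=K\otimes^{\mathbf L}\cO^\flat/\varpi$ is the sheaf $\Omega^q$ of differential forms on $\cW\otimes\cO/p$.

(P2) The map $\varphi$ is a semilinear isomorphism $K\to L\eta_\varpi K$, followed by the natural map to $K$. (The functor $L\eta$ commutes here with reduction mod $p$ by \cite[Lemma~5.16]{Bh}.)

(P3) For each open formal subscheme ${\mathfrak U}$, with generic fiber ${\mathfrak U}_C$, the complex $R\Gamma({\mathfrak U}_C,\bbF_p)$ is the fiber of $\varphi-1$ on $R\Gamma({\mathfrak U},K)[1/\varpi]$, compatibly with products.

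By (P1), $R\Gamma(\cW,K)$ is perfect and satisfies the K\"unneth formula. By (P2), (P3) and Lang's theorem,
$$R\Gamma(\cW,K)[1/\varpi]=R\Gamma(W,\bbF_p)\otimes C^\flat,$$
with $\varphi$ acting through the second factor.

Suppose that a finite group $G$ acts on $\cW$. The image of $H^s(G,R\Gamma(\cW,K))$ is then a lattice
$$\fM^s_G(\cW)\subset H^s_G(W,\bbF_p)\otimes C^\flat .$$
We omit $G$ when it is trivial. The {\bf pole order} of a class $\omega$ is
$$\nu(\omega)=\inf\{\val(z)\mid z\in C^\flat,\ z\omega\in\fM_G^s(\cW)\}.$$
It does not increase under pull-back by equivariant maps of models, and $\nu(\omega\omega')\le\nu(\omega)+\nu(\omega')$.

We will use the Nygaard filtration in the following form. Represent $K$ equivariantly by a torsion-free complex $D$ in non-negative degrees. For $i\ge0$ let $K_i\subset D$ be the subcomplex which equals $D^q$ in degrees $q<i$, and
$$\{x\in\varpi^{q-i}D^q\mid dx\in\varpi^{q-i+1}D^{q+1}\}$$
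in degrees $q\ge i$. Then $K_0=L\eta_\varpi K$ and $\varpi K_{i+1}\subset K_i\subset K_{i+1}$. From the definition and (P1) we get
\begin{equation}
\label{nygaard}
K_i/\varpi K_{i+1}\simeq\tau_{\le i}\bar K,\qquad
K_{i+1}/K_i\simeq(\Omega^{i+1}\to\Omega^{i+2}\to\cdots).
\end{equation}
In the second formula $\Omega^q$ is placed in degree $q$, the differential is the Bockstein, and the quasi-isomorphism sends $x$ to the class of $\varpi^{i+1-q}x$. In particular, $K_i\simeq K$ for $i\ge\dim W$.

\begin{lemma}
\label{support}
Let $0\le c\le s$. If $\omega\in H^s_G(W,\bbF_p)$ vanishes outside a $G$-invariant closed subset of codimension $\ge c$, then $\nu(\omega)\le s-c$.
\end{lemma}

\begin{pf}
Let $Z$ be the special fiber of the closure of that subset. By flatness it has codimension $\ge c$ in the special fiber of $\cW$. Locally $\cW\otimes\cO/p$ is a constant deformation of its special fiber, so $\Omega^q$ is locally a direct sum of copies of the structure sheaf of a non-singular variety. Hence $H^m_Z(\Omega^q)=0$ for $m<c$, and the same holds equivariantly.

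Put $i=s-c$. By (\ref{nygaard}), $K/K_i$ is an iterated extension of complexes $\Omega^q[-q]$ with $q>i$. Therefore $H^s_{G,Z}(K_i)\to H^s_{G,Z}(K)$ is surjective. Let ${\mathfrak N}\subset\fM^s_G(\cW)$ be the image of $H^s_{G,Z}(K)$. Since $\varpi^iK_i\subset K_0$, (P2) gives $\varpi^i{\mathfrak N}\subset\varphi({\mathfrak N})$.

The class $\omega$ vanishes on the generic fiber of the formal open complement of $Z$. By (P3), $z\omega\in{\mathfrak N}$ for some $z\ne0$. As $\varphi(\omega)=\omega$, it follows that $(\varpi^iz)^{1/p}\omega\in{\mathfrak N}$. Iterating, we obtain scalars whose valuations tend to $i$.
\end{pf}

\begin{lemma}
\label{divisors}
Let $X=X_l$ and $\cX=\cX_l$. Each $H^k(\cX,K)$ is free, and the lattice $\fM=\fM^k(\cX)$ is contained in ${\mathfrak T}=H^k(X,\bbF_p)\otimes\cO^\flat$. Let $\lambda_1\le\lambda_2\le\cdots$ be the valuations of the elementary divisors of this inclusion. Let $a_1\le a_2\le\cdots$ be the list in which $a$ occurs $h^{a,k-a}(X)$ times. Then
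$$|\lambda_m-a_m|\le k/p,\qquad\sum_m\lambda_m=\frac k2\dim H^k(X).$$
\end{lemma}

\begin{pf}
By (\ref{nygaard}), $K_i/\varpi K_i$ is an iterated extension of the complexes $\Omega^q[-q]$, each taken once. So the closed fiber of the perfect complex $R\Gamma(\cX,K_i)$ has total dimension at most $\sum h^{a,b}(X)$, which is that of its generic fiber. All its cohomology modules are therefore free. With $\fM_i=H^k(\cX,K_i)$ we obtain lattices $\varphi(\fM)=\fM_0\subset\fM_1\subset\cdots\subset\fM$.

We first show that $\varphi(\fM)\subset\fM$ has elementary divisors $\varpi^{a_m}$; this is an analogue of Mazur's theorem \cite{Ma}. Define the length of a finitely presented torsion module as the sum of the valuations of its elementary divisors. Comparing lengths, we see that the spectral sequence $H^b(\Omega^a)\Rightarrow H^{a+b}(\bar K)$ degenerates. Thus $\fM_i/\varpi\fM_{i+1}=H^k(\tau_{\le i}\bar K)$ is free over $\cO^\flat/\varpi$ of rank $\sum_{a\le i}h^{a,k-a}(X)$, and injects into $\fM/\varpi\fM$. Injectivity gives $\fM_i=\fM\cap\varpi^{-i}\fM_0$ by induction. Since the image of this module in $\fM/\varpi\fM$ is free of the stated rank for every $i\ge0$, the elementary divisors are as claimed.

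Next, $\varphi({\mathfrak T})={\mathfrak T}$, so the position of $\varphi(\fM)$ relative to ${\mathfrak T}$ is given by the numbers $p\lambda_m$. From $\varphi(\fM)\subset\fM$ we get $p\lambda_1\ge\lambda_1$, that is, $\fM\subset{\mathfrak T}$. Lemma~\ref{support} with $c=0$ gives $z{\mathfrak T}\subset\fM$ when $\val(z)=k$. Comparing the positions of $\varphi(\fM)$ relative to ${\mathfrak T}$ and to $\fM$, we find
$$p\lambda_m-k\le(p-1)a_m\le p\lambda_m .$$
This proves the estimate, as $0\le a_m\le k$. Taking determinants gives $p\sum\lambda_m=\sum\lambda_m+(p-1)\sum a_m$, and the last formula follows by Hodge symmetry.
\end{pf}

By the freeness just proved, if $\cW'$ is a product of models $\cX_l$ with trivial $G$-action, then
\begin{equation}
\label{kunneth}
\fM^*_G(\cW\times\cW')=\fM^*_G(\cW)\otimes\fM^*(\cW').
\end{equation}
In the rest of this section $X$ is one of the $X_l$, and $G$ is again the cyclic group acting on $Y=X^p$ and on its model $\cX^p$.

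\begin{lemma}
\label{power}
For $u\in H^k(X,\bbF_p)$ and $i>0$ we have $\nu(P(u)v^i)=p\,\nu(u)$.
\end{lemma}

\begin{pf}
The complex $R\Gamma(\cX,K)$ is the direct sum of its shifted cohomology modules. Over the field $C^\flat$ such a splitting is unique up to homotopy. By the equivariant K\"unneth formula, $\fM^*_G(\cX^p)$ is therefore the image of $H^*(G,\fM^*(\cX)^{\otimes p})$.

Let $\{e_m\}$ be a homogeneous basis of $\fM^*(\cX)$. The $G$-module $\fM^*(\cX)^{\otimes p}$ is the sum of a free module and the trivial modules spanned by the $e_m^{\otimes p}$. So the classes $P(e_m)v^i$ are part of a basis of $\fM_G^*(\cX^p)$. If $u=\sum z_me_m$, then $P(u)v^i=\sum z_m^pP(e_m)v^i$, and the lemma follows.
\end{pf}

We now make our first choice of $\Theta$. Fix a hyperplane class $\eta$ on each $X_l$, independently of $p$. For $0\le m\le e=\dim X_l$, let $\theta_{l,m}\in H^{2m}(X_l\times X_l,\bbQ)$ be the correspondence which inverts $\eta^{e-m}\colon H^m\to H^{2e-m}$ and is zero in other degrees. For large $p$ these classes are $p$-integral. Let $\Theta_{\rm odd}$ be the set of their reductions, and take $\kappa=\bbF_p$. The K\"unneth projectors of $X_l$ are composites of the $\theta_{l,m}$ with powers of $\eta$, so they are admissible.

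\begin{lemma}
\label{admpole}
Let $\Theta=\Theta_{\rm odd}$.

i) Every morphism $H^k(X_l)\to H^k(X_{l'})$ in $\cC$ maps $\fM^k(\cX_l)$ into $\fM^k(\cX_{l'})$.

ii) If $f\colon H^k(X_l)\langle j\rangle\to H(A)$ is a morphism in $\cC$ and $x\in H^k(X_l)$, then the image of $\beta^*f(x)$ in $H^*_G(Y)$ has pole order $\le\nu(x)+j$.
\end{lemma}

\begin{pf}
Let $e=\dim X_l$. By Lemma~\ref{divisors} in degree $2e$, integration over $X_l$ lowers pole orders by at least $e$. By Lemma~\ref{support}, $\nu(\eta)\le1$. So if $\val(z)=e-m$, then $z\eta^{e-m}$ maps $\fM^m(\cX_l)$ into $\fM^{2e-m}(\cX_l)$. It is onto, because $\eta^{e-m}$ is an isomorphism mod $p$ and the formula for $\sum\lambda_m$ shows that the determinant is a unit. Thus the operator $\theta_{l,m}$ lowers pole orders by $e-m$. Consequently the functional $\int_{X_l\times X_l}(\,\cdot\,)\,\theta_{l,m}$ lowers them by at least $2e-m$, which is half the amount by which it lowers degrees.

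By Lemma~\ref{support}, an algebraic class on a product of the $X_l$ has pole order at most half its degree. By (\ref{kunneth}) and the previous paragraph, so does every admissible class on such a product. A morphism as in (i) is given by an admissible class of degree $2e$, followed by integration over $X_l$. This proves (i).

The restriction of $\beta$ to $(Y\times E_r)/G$ is an algebraic correspondence. So $\beta^*f$ is given by a class of degree $2(e+j)$ in $H^*_G(Y\times X_l)$ which is a combination of expressions (\ref{adm}), with $Z$ a cycle on $(Y\times E_r)/G\times X_l\times W'$. We may take $r$ large compared with the codimensions of these cycles. Arguing as before, it suffices to show that if $Z$ has codimension $c$, then its class in $H^{2c}_G(Y\times X_l\times W')$ has pole order $\le c$.

Pull $Z$ back to $Y\times E_r\times X_l\times W'$, and take its closure $\bar Z$ in $Y\times\bbP_r\times X_l\times W'$. Cohomology with supports in $\bar Z$ vanishes below degree $2c$, so the invariant cycle $\bar Z$ has a unique equivariant class with these supports. This class has pole order $\le c$ by Lemma~\ref{support}. By homotopy invariance for $\bbA_r$, its restriction to the origin of $\bbP_r$ is the class of $Z$. The action on $\bbP_r$ and the origin are defined over $\bbZ$, so this restriction does not increase the pole order.
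\end{pf}

\section{Irrationality theorems}

Let $\xi\in\groth$ satisfy $h^{a,b}(\xi)\ne0$, where $a-b\ge2$. Put $k=a+b$. By resolution of singularities we can write $\xi=\sum_l\varepsilon_l[X_l]$, with $\varepsilon_l=\pm1$ and $X_l$ connected, non-singular and projective. We use these varieties in \S5, and define $j$ and $n$ by (\ref{jn}). From (\ref{defect}) we get
\begin{equation}
\label{total}
\mu_p(\zeta_\xi(t))\equiv R(t)+\delta t^p\pmod{t^{p+1}},\qquad
R=\prod_lR_{X_l}^{\varepsilon_l},\quad\delta=\sum_l\varepsilon_l\delta_{X_l}.
\end{equation}
Here $R$ is a quotient of polynomials of degree $\le B$ with constant term $1$.

\begin{prop}
\label{even}
If $k$ is even and $p$ is large, the data of \S5 can be chosen so that $\delta\ne0$.
\end{prop}

\begin{pf}
Choose bases of the spaces $H^*(X_l,\bbC)$ consisting of classes of pure Hodge type. There is a finitely generated subring of $\bbC$ over which they are bases of the integral cohomology modulo torsion. For large $p$ this ring admits a homomorphism to $\kappa=\overline\bbF_p$. By reduction we obtain a bigrading on the cohomology, with coefficients in $\kappa$, of every product of the $X_l$. It is compatible with products and integration, and algebraic classes have type $(c,c)$. We give $H(L)$ the type $(1,1)$.

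Let $\Theta$ consist of all classes of type $(c,c)$, for any $c$, on the $X_l\times X_{l'}$. Admissible classes on products of the $X_l$ are then sums of classes of type $(c,c)$. So morphisms between twists of the cohomology of such products preserve types. The lines $V_\alpha$ spanned by our basis vectors are objects of $\cC$, and two of them are isomorphic if they have the same type.

Let $V$ be one of these lines, of type $(a,b)$. Put $T=V^{\otimes p}$. It has type $(pa,pb)$ and degree $pk=n$. Let $X=X_l$. Since $pa-pb>d$, there are no non-zero morphisms in either direction between $T$ and any twist of $H(X)$.

Suppose that $f\colon T\to A'$ and $g\colon A'\to T$ satisfy $gf=1$. Then $\rho^*f=0$ and $g\iota^*=0$. By Lemma~\ref{degn}(i), the image of $f$ lies in the image of $\iota^*$, so $gf=0$. This contradiction shows that $m_T(A')=0$.

Only the terms $r_\alpha=[V_\alpha^{\otimes p}]$ of (\ref{defect}) can therefore contribute to $m_T$, and $m_T(\delta_X)=-h^{a,b}(X)$. Hence $m_T(\delta)=-h^{a,b}(\xi)\ne0$.
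\end{pf}

For odd $k$ we need one more lemma.

\begin{lemma}
\label{semisimple}
Let $\Theta=\Theta_{\rm odd}$. For large $p$, the endomorphism algebra of $\bigoplus_lH^k(X_l)$ in $\cC$ is semisimple.
\end{lemma}

\begin{pf}
Define admissible classes with rational coefficients by (\ref{adm}), using the $\theta_{l,m}$. Let $\cE$ be the algebra of endomorphisms of $\bigoplus_lH^k(X_l,\bbQ)$ which they induce. It consists of morphisms of Hodge structures. The projectors of the Lefschetz decomposition are polynomials in $\eta$ and the $\theta_{l,m}$. So the isomorphism $H^k(X_l)\to H^{2\dim X_l-k}(X_l)$ defining the standard polarization is admissible, and so is its inverse. Transposes of admissible correspondences are admissible. Thus $\cE$ is stable under adjunction with respect to a polarization, and it is semisimple by the Hodge--Riemann relations.

Let $\cE_\bbZ\subset\cE$ be the order preserving the integral lattice. It does not depend on $p$. For large $p$, the algebra $\cE_\bbZ/p$ is semisimple and acts faithfully on mod $p$ cohomology. Every admissible endomorphism mod $p$ lifts to $\cE_\bbZ\otimes\bbZ_{(p)}$. Conversely, for large $p$ the finitely many generators of $\cE_\bbZ$ are $p$-integral combinations of classes (\ref{adm}). So $\cE_\bbZ/p$ is the algebra in question.
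\end{pf}

\begin{prop}
\label{odd}
If $k$ is odd and $p$ is large, the data of \S5 can be chosen so that $\delta\ne0$.
\end{prop}

\begin{pf}
Take $\Theta=\Theta_{\rm odd}$, and let the $V_\alpha$ be the spaces $H^m(X_l)$. We may assume that $a$ is maximal with $h^{a,k-a}(\xi)\ne0$. As $k$ is odd, $a\ge(k+3)/2$.

Let $V$ be a direct summand of $\bigoplus_lH^k(X_l)$ in $\cC$. By Lemma~\ref{admpole}(i) it inherits a lattice $\fM(V)\subset V\otimes\cO^\flat$. Let $w(V)$ be the number of elementary divisors of this inclusion with valuation $>a-\frac12$. By the same lemma, $w$ is additive and depends only on the isomorphism class of $V$. Since $k/p<\frac12$, Lemma~\ref{divisors} gives
$$\sum_l\varepsilon_l\,w(H^k(X_l))=\sum_{a'\ge a}h^{a',k-a'}(\xi)=h^{a,b}(\xi)\ne0 .$$
So there is an indecomposable summand $V$ of some $H^k(X_l)$ with
$$w(V)>0,\qquad\sum_l\varepsilon_l\,m_V(H^k(X_l))\ne0 .$$
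It is not negligible, because $\dim V<p$. As $w(V)>0$, some $x\in V$ satisfies
\begin{equation}
\label{big}
\nu(x)>a-\tfrac12>\tfrac{k+1}2 .
\end{equation}

Put $T=V\langle j\rangle$, and let $X$ be any of the $X_l$. Suppose that $f\colon T\to A'$ is the inclusion of a direct summand. By Lemma~\ref{degn}(ii), $\rho^*f$ gives an injective morphism $V\to H^k(X)$. By Lemma~\ref{semisimple} it has a left inverse in $\cC$. So $u=\rho^*f(x)$ satisfies $\nu(u)=\nu(x)$, by Lemma~\ref{admpole}(i).

The image of $\beta^*f(x)$ in $H^n_G(Y)$ is a non-zero multiple of $P(u)v^{(p-1)/2}$. Lemmas~\ref{power} and~\ref{admpole}(ii) now give
$$p\,\nu(x)\le\nu(x)+j=\nu(x)+\tfrac{k+1}2(p-1),$$
contrary to (\ref{big}). Hence $m_T(A')=0$.

The $r_\alpha$ involve only objects of even degree, while $T$ has odd degree $n$. So (\ref{defect}) gives $m_T(\delta_X)=-m_V(H^k(X))$. By the choice of $V$, $m_T(\delta)\ne0$.
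\end{pf}

\begin{thm}
\label{strong}
Let $\xi\in\groth$ satisfy $h^{a,b}(\xi)\ne0$ for some $a,b$ with $|a-b|\ge2$. For every $D$ there are a field $F$ and a homomorphism $\mu\colon\cM\to F$ such that $\mu(\zeta_\xi(t))$ is not a root of any non-zero $P(t,y)\in F[t,y]$ of degree $\le D$ in each variable. In particular, $\zeta_\xi(t)$ is not determinantally rational over $\cM$, and it satisfies no polynomial equation whose coefficients generate the unit ideal of $\cM$.
\end{thm}

\begin{pf}
By Hodge symmetry we may assume $a>b$. Choose a prime $p>D(B+1)$ to which Proposition~\ref{even} or~\ref{odd} applies. Compose $\mu_p$ with a homomorphism $\cR\to F$ provided by Lemma~\ref{reduced} for the element $\delta$. The composite $\mu$ extends to $\cM$. By (\ref{total}), $\mu(\zeta_\xi)$ differs from the image of $R$ by a series of order exactly $p$. The first assertion follows from Lemma~\ref{approx}.

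A polynomial whose coefficients generate the unit ideal remains non-zero in every field. If $\zeta_\xi$ were determinantally rational, then by Lemma~\ref{hankel} its image in every field would satisfy a linear equation of bounded degree. Both possibilities contradict the first assertion.
\end{pf}

Theorem~\ref{main} follows, since global or determinantal rationality over any of the three rings implies determinantal rationality over $\cM$.

\smallskip\noindent{\bf Proof of Corollary~\ref{ci}.}
By \cite{Ra}, the non-linear non-singular complete intersections of dimension $\ge2$ with $h^{a,b}=0$ for all $|a-b|\ge2$ are the following: quadrics, intersections of two quadrics, cubic surfaces, odd-dimensional intersections of three quadrics, cubic fivefolds, and threefolds of types $(3)$, $(4)$ and $(2,3)$. All others have irrational zeta-function by Theorem~\ref{main}. The first three kinds have globally rational zeta-function by Proposition~\ref{quadrics} and \cite[Theorem~3.9]{LL2}.
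\qed\smallskip

\begin{remark}
Theorem~\ref{main} holds over every field of characteristic $0$. Indeed, determinantal rationality consists of countably many identities, each valid over a finitely generated subfield. They all hold over a countable subfield, which can be embedded in $\bbC$.
\end{remark}

\section{Two questions}

The measure in Theorem~\ref{strong} depends on $D$, so the theorem leaves the following open.

\begin{question}
Under the hypothesis of Theorem~\ref{main}, does $\zeta_X(t)$ fail to be pointwise rational?
\end{question}

To answer this with a single measure $\mu_p$, one would need an analogue of Proposition~\ref{pure} for all the varieties $\Sym^{p^r}X$.

Theorem~\ref{main} has no converse in general, as the surfaces with $p_g=0$ and Kodaira dimension $\ge0$ show \cite{LL2}. For complete intersections, only the families excluded in Corollary~\ref{ci}(ii) are beyond its reach.

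\begin{question}
Does any member of these families have rational zeta-function? In particular, does any non-singular cubic threefold?
\end{question}

\end{document}
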